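\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{remark}{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\GL}{\mathrm{GL}_2^+(\bR)}
\newcommand{\id}{\mathrm{id}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\tr}{\operatorname{tr}}

\title{Algebraically Primitive and Hyperelliptic with $\lambda_2>1/2$ Implies a Regular Polygon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that in every genus $g\ge 3$, Veech's regular polygons generate the only algebraically primitive Teichm\"uller curves of hyperelliptic surfaces whose second Lyapunov exponent exceeds $1/2$. Together with one further case, this classifies the algebraically primitive curves in all but $g-1$ of the hyperelliptic loci of genus $g$. The published classifications concern two of these loci. The main new contribution is a conservation law that holds for Veech surfaces in every stratum: the normalized moments of the Galois conjugate eigenforms, taken against the flat area, are constant on the Teichm\"uller curve. We use it to find an eigenform that gives a coordinate on the quotient sphere. We then expand the periods of this eigenform at a critical point of its period map, and the expansion determines the equation of the surface.
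\end{abstract}

\tableofcontents

\section{Introduction}

A splitting of the Hodge bundle over a Teichm\"uller curve strongly restricts the surfaces on the curve. Aulicino, Benirschke and Norton \cite{ABN} proved that in genus three a zero Lyapunov exponent, which there means a unitary summand, occurs only for the Eierlegende Wollmilchsau. They expand the period matrix at a cusp and find a non-zero term where the splitting forbids one. The other basic source of splittings is the trace field. Each of its embeddings contributes a summand of rank two \cite{MollerVHS}, and a Veech surface is \emph{algebraically primitive} if these summands fill the whole cohomology. We ask which surfaces admit such a complete splitting.

In genus two there are infinitely many algebraically primitive Teichm\"uller curves, and they are classified; see the survey \cite{McMullenSurvey}. In each higher genus there are finitely many \cite{EFW}, as was first shown in special cases in \cite{MollerFinite, BHM, Apisa}. These results do not list the curves. The first complete list in a component of a stratum with $g>2$ was obtained by Winsor \cite{Winsor} for $\mathcal H^{hyp}(2,2)$. Recently Lee showed that only regular polygons occur in $\mathcal H^{hyp}(g-1,g-1)$ for $g\ge3$ \cite{LeeA}, and in $\mathcal H^{hyp}(2g-2)$ for $g\ge5$ \cite{LeeB}. We prove

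\begin{theorem}\label{Main}
Let $(X,\omega)$ be an algebraically primitive Veech surface of genus $g\ge3$ such that $X$ is hyperelliptic. Assume that $\omega$ has a zero of order at least three, or a double zero that is not a Weierstrass point, or exactly two simple zeros. Then $(X,\omega)$ lies in the $\GL$-orbit of one of the following:
\begin{itemize}
\item the double regular $(2g+1)$-gon or the regular $(4g+2)$-gon, where $2g+1$ is prime;
\item the regular $4g$-gon, where $g$ is a power of two.
\end{itemize}
\end{theorem}

One of the first two conditions on $\omega$ holds if and only if $\lambda_2>1/2$ (Section~\ref{HypSect}).

The hyperelliptic translation surfaces of genus $g$ fall into loci indexed by the orders $d_i$ of the zeros of $\omega^2$ on the quotient sphere, subject to $\sum\lceil d_i/2\rceil=g-1$. There are more such loci than partitions of $g-1$. The two components studied by Winsor and Lee are the loci with a single $d_i$. Theorem~\ref{Main} recovers their results by a different method, and it covers every other locus except the $g-1$ loci of type $(2^a,1^{g-1-a})$ with $a\ne1$. Our argument does not reach those loci, and we do not classify non-hyperelliptic Veech surfaces.

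The proof has two ingredients, neither of which assumes algebraic primitivity. The first holds in every stratum. For an embedding $\sigma$ of the trace field, let $\omega_\sigma$ be the corresponding eigenform, let $\lambda_\sigma$ be its Lyapunov exponent, and put $\phi_\sigma=\omega_\sigma/\omega$. Write $\ell(\chi)$ for the average of a function $\chi$ with respect to the flat area.

\begin{theorem}\label{Conservation}
Let $(X,\omega)$ be any Veech surface, and let $\sigma_1,\dots,\sigma_k$ be embeddings of its trace field, not necessarily distinct, such that $\sum_j(1-\lambda_{\sigma_j})<2$. Then
\[
\frac{\ell(\phi_{\sigma_1}\cdots\phi_{\sigma_k})^2}{\ell(\phi_{\sigma_1}^2)\cdots\ell(\phi_{\sigma_k}^2)}
\]
is a constant function on the Teichm\"uller curve.
\end{theorem}

The second moments $\ell(\phi_\sigma\phi_{\sigma'})$ are the entries of Forni's $B$-form \cite{Forni}, the derivative of the period matrix used in \cite{ABN}. Theorem~\ref{Conservation} says that they determine the higher moments up to constants. At the cusps this gives identities among the cylinders in different directions (Corollary~\ref{CuspCor}). In the hyperelliptic case it produces an eigenform for which $\phi_\sigma$ has degree one on the quotient sphere. The second ingredient identifies the surfaces with such an eigenform.

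\begin{theorem}\label{DegreeOne}
Let $(X,\omega)$ be a hyperelliptic Veech surface of genus $g\ge3$. Suppose that for some $\sigma\neq\id$, the function $\phi_\sigma$ has degree one on the quotient sphere at the general point of the Teichm\"uller curve. Then for some $s$, the $\GL$-orbit of $(X,\omega)$ contains the form $dx/y$ on the curve $y^2=1-x^s$ or on the curve $y^2=x(1-x^s)$.
\end{theorem}

These are the double regular $s$-gon and the regular $2s$-gon of \cite{Veech}. The proof takes from \cite{ABN} the idea of contradicting a splitting by one term in an expansion of periods. There the expansion is at a cusp and comes from the jump problem \cite{HuNorton}. We expand instead at an interior point where the period map of $\omega_\sigma$ is critical. (For these period maps and their derivatives, see \cite{MollerZagier}.) Near such a point the Teichm\"uller curve is obtained by regluing a single disc of the sphere, as in a classical Schiffer variation \cite{SchifferSpencer}. The relevant periods can then be computed by hand, for all genera at once.

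Section~\ref{PrelimSect} fixes notation and collects the known facts that we use. Theorem~\ref{Conservation} is proved in Section~\ref{MomentSect}, and the expansion at a critical point is set up in Section~\ref{AsympSect}. In Section~\ref{MainSect} we deduce Theorem~\ref{Main} and reduce Theorem~\ref{DegreeOne} to three cases, which are treated in Sections~\ref{Case1Sect} and~\ref{Case23Sect}.

\section{Preliminaries}\label{PrelimSect}

\subsection{Eigenforms}

Let $(X,\omega)$ be a Veech surface of area one with trace field $K$. Let $Z$ be the set of zeros of $\omega$, and let $m_z$ be the order of $z\in Z$. Write $\omega=d\xi+i\,d\eta$. The Teichm\"uller disc is the family $(X_\tau,\omega_\tau)$, $\tau\in\bH$, with
\[
\omega_\tau=d\xi+\tau\,d\eta
\]
on a fixed underlying surface. Its quotient by a torsion-free subgroup $\Gamma$ of finite index in the affine group is a finite cover $C$ of the Teichm\"uller curve. We use two theorems of M\"oller.

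\begin{itemize}
\item For each embedding $\sigma\colon K\to\bR$, the cohomology $H^1(X,\bR)$ contains a sub-variation of Hodge structure $W_\sigma$ of rank two. Here $W_{\id}=\langle d\xi,d\eta\rangle$, and $W_\sigma$ is its Galois conjugate. The $W_\sigma$ are symplectic and pairwise orthogonal \cite{MollerVHS}.
\item The difference of two zeros of $\omega$ is torsion in the factor of the Jacobian corresponding to $\bigoplus W_\sigma$ \cite{MollerTorsion}.
\end{itemize}

The \emph{eigenform} $\omega_\sigma$ spans $W_\sigma^{1,0}$. By the second theorem, the period of $\omega_\sigma$ along a path between two zeros equals its period along a fixed rational absolute cycle. Hence we can scale $\omega_\sigma$ so that
\begin{equation}\label{Periods}
[\omega_\sigma]=a_\sigma+\varphi_\sigma(\tau)\,b_\sigma\quad\text{in } H^1(X,Z;\bC),
\end{equation}
where $a_\sigma,b_\sigma$ are fixed real classes whose absolute images have intersection number one. The \emph{period map} $\varphi_\sigma\colon\bH\to\bH$ is holomorphic and equivariant for the monodromy of $W_\sigma$. We set
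\[
h_\sigma=\frac{d\varphi_\sigma}{d\tau},\qquad \phi_\sigma=\frac{\omega_\sigma}{\omega_\tau},\qquad \ell(\chi)=\int_X\chi\,d\xi\wedge d\eta .
\]
In particular $\phi_{\id}=h_{\id}=1$.

\begin{lemma}\label{Divisors}
If $h_\sigma$ and $h_{\sigma'}$ have the same divisor on $\bH$, then $\sigma=\sigma'$. In particular, $h_\sigma$ has a zero for every $\sigma\ne\id$.
\end{lemma}

\begin{proof}
The pullback $\rho_\sigma$ of the hyperbolic metric by $\varphi_\sigma$ descends to $C$. A Galois conjugate of a non-trivial unipotent matrix is non-trivial and unipotent. So in suitable coordinates at a cusp, $\varphi_\sigma(\tau+1)=\varphi_\sigma(\tau)+c$ with $c>0$, and $\varphi_\sigma-c\tau$ extends holomorphically to the cusp. Therefore $\rho_\sigma/\rho_{\id}$ tends to one at each cusp.

If the divisors agree, then $u=\log(\rho_\sigma/\rho_{\sigma'})$ is smooth on $C$ and tends to zero at the cusps. Locally it satisfies $\Delta u=\rho_\sigma^2-\rho_{\sigma'}^2$, so $u=0$ by the maximum principle. Thus $\varphi_\sigma$ and $\varphi_{\sigma'}$ differ by an isometry of $\bH$, and $\sigma(\tr\gamma^2)=\sigma'(\tr\gamma^2)$ for all $\gamma\in\Gamma$. The trace of any hyperbolic element generates $K$ \cite{KenyonSmillie}, so $\sigma=\sigma'$.
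\end{proof}

\subsection{Weights}

Let $\chi$ be a meromorphic function with poles only on $Z$. Its \emph{weight at $z$} is its pole order at $z$ divided by $m_z+1$. We write $\wt\chi$ for the largest of these weights and $0$. Thus $\chi=O(r^{-\wt\chi})$, where $r$ is the flat distance to $Z$, and $\chi\omega$ is holomorphic if and only if $\wt\chi<1$. Let $\epsilon_\sigma<1$ be the weight of $\phi_\sigma$ for general $\tau$.

After passing to a finite cover, the family over $C$ extends to a semistable family over the compactification $\overline C$, and each zero $z$ gives a section that avoids the nodes. The line bundle $\cL_\sigma$ spanned by $\omega_\sigma$ extends to $\overline C$, and $\lambda_\sigma=\deg\cL_\sigma/\deg\cL_{\id}$ \cite{BouwMoller}. The cotangent line $\Psi_z$ at $z$ has degree $\deg\cL_{\id}/(m_z+1)$ \cite{ChenMoller}. The following observation underlies \cite{YuZuo}.

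\begin{lemma}\label{PoleOrder}
We have $\epsilon_\sigma\le1-\lambda_\sigma$. If the general weight of $\phi_\sigma$ at $z$ equals $1-\lambda_\sigma$, then the leading coefficient of $\phi_\sigma$ at $z$ does not vanish for any $\tau$.
\end{lemma}

\begin{proof}
Let $p$ be the general pole order at $z$. The leading coefficient of $\omega_\sigma$ is a non-zero map $\cL_\sigma\to\Psi_z^{m_z+1-p}$. Hence $\lambda_\sigma\le1-p/(m_z+1)$, and the map has no zeros if equality holds.
\end{proof}

\subsection{Hyperelliptic Loci}\label{HypSect}

Suppose that $X$ is hyperelliptic. The involution negates every holomorphic form, so it is affine and persists along the Teichm\"uller disc. The quadratic differential $q=\omega^2$ and the functions $\phi_\sigma$ descend to $\bP^1$.

Let $z_i$ be the zeros of $q$ on $\bP^1$, let $d_i$ be their orders, and put $N_i=(d_i+2)/2$. Then $q$ has $4+\sum d_i$ simple poles. If $d_i$ is odd, then $z_i$ lifts to a Weierstrass point where $\omega$ vanishes to order $d_i+1$. If $d_i$ is even, it lifts to two zeros of order $d_i/2$. A pole of order $k$ at $z_i\in\bP^1$ has weight $k/N_i$.

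Yu and Zuo \cite{YuZuo} proved that the Harder--Narasimhan slopes of the Hodge bundle, divided by $\deg\cL_{\id}$, are
\begin{equation}\label{Slopes}
1\qquad\text{and}\qquad 1-k/N_i\quad\text{for all $i$ and all integers }0<k<N_i .
\end{equation}
For an algebraically primitive surface the Hodge bundle is $\bigoplus\cL_\sigma$, so these numbers are the $\lambda_\sigma$. In particular $\lambda_2>1/2$ if and only if some $d_i\ge3$. The hypothesis of Theorem~\ref{Main} says that $\max d_i\geq3$, or that $\max d_i=2$ and the maximum is attained once.

\section{Flat Geometry and the Moments of Eigenforms}\label{MomentSect}

\subsection{The Conservation Law}

In this section a dot denotes the derivative in $\tau$ at a fixed point of the underlying surface. Near $z\in Z$, the function $\phi_\sigma$ is a Laurent series in $(\xi+\tau\eta)^{1/(m_z+1)}$ with coefficients holomorphic in $\tau$. Since $\eta/(\xi+\tau\eta)$ is bounded, $\phi_\sigma$, $\dot\phi_\sigma$ and $\ddot\phi_\sigma$ are all $O(r^{-\epsilon_\sigma})$, locally uniformly in $\tau$. Moreover,
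\begin{equation}\label{Derivs}
\dot\omega_\sigma=\dot\phi_\sigma\,\omega_\tau+\phi_\sigma\,d\eta,\qquad
\ddot\omega_\sigma=\ddot\phi_\sigma\,\omega_\tau+2\dot\phi_\sigma\,d\eta .
\end{equation}
These forms are closed on $X\setminus Z$, and their relative periods are the derivatives of those of $\omega_\sigma$.

By \eqref{Periods} and \eqref{Derivs},
\[
\ell(\phi_\sigma\phi_{\sigma'})=\int_X\omega_\sigma\wedge\dot\omega_{\sigma'}=\delta_{\sigma\sigma'}\,h_\sigma .
\]
This is the variational formula for the $B$-form. Away from the zeros of $h_\sigma$, choose a local square root and define
\[
e_\sigma=\phi_\sigma/\sqrt{h_\sigma},\qquad\text{so that}\qquad \ell(e_\sigma e_{\sigma'})=\delta_{\sigma\sigma'} .
\]

\begin{proposition}\label{Key}
If $\chi$ is meromorphic on $X_\tau$ with poles only on $Z$, and $\wt\chi+\epsilon_\sigma<2$, then $\ell(\dot e_\sigma\chi)=0$.
\end{proposition}

\begin{proof}
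We omit the index $\sigma$ from $\phi$, $h$, $e$ and $\epsilon$. By \eqref{Periods}, all relative periods of $\ddot\omega_\sigma-(\dot h/h)\dot\omega_\sigma$ vanish. This form is therefore $dF$ for a function $F$ that vanishes on $Z$, and $F=O(r^{1-\epsilon})$. By \eqref{Derivs},
\[
\omega_\tau\wedge dF=\Big(2\dot\phi-\frac{\dot h}{h}\phi\Big)\,d\xi\wedge d\eta=2\sqrt h\,\dot e\;d\xi\wedge d\eta .
\]
The form $\chi\omega_\tau$ is closed on $X\setminus Z$, so $\chi\,\omega_\tau\wedge dF=-d(F\chi\,\omega_\tau)$. Apply Stokes' theorem to the complement of the $r$-neighborhood of $Z$. The boundary term is $O(r^{2-\epsilon-\wt\chi})$, which tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Conservation}]
We prove the statement under the assumption $\sum_j\epsilon_{\sigma_j}<2$, which is weaker by Lemma~\ref{PoleOrder}. The quotient in the theorem is $\ell(e_{\sigma_1}\cdots e_{\sigma_k})^2$. The bounds above allow us to differentiate under the integral, and
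\[
\frac{d}{d\tau}\,\ell(e_{\sigma_1}\cdots e_{\sigma_k})=\sum_j\ell\Big(\dot e_{\sigma_j}\prod_{i\ne j}e_{\sigma_i}\Big)=0
\]
by Proposition~\ref{Key}.
\end{proof}

\begin{corollary}\label{Products}
Let $(X,\omega)$ be algebraically primitive, and suppose that $\epsilon_\sigma+\epsilon_{\sigma'}<1$. Then $e_\sigma e_{\sigma'}=\sum_\upsilon n_{\sigma\sigma'}^\upsilon e_\upsilon$, where the coefficients are locally constant in $\tau$.
\end{corollary}

\begin{proof}
The form $e_\sigma e_{\sigma'}\omega_\tau$ is holomorphic, so it is a combination of eigenforms. The coefficient of $e_\upsilon$ is $\ell(e_\sigma e_{\sigma'}e_\upsilon)$, and $\epsilon_\sigma+\epsilon_{\sigma'}+\epsilon_\upsilon<2$.
\end{proof}

\subsection{A Criterion in Terms of Cylinders}

The next result is not needed for Theorem~\ref{Main}. We record it because it can be checked directly on a flat surface in any stratum. In a periodic direction, let the cylinders have areas $A_i$ and circumferences $w_i$, scaled so that $\sum A_i=1$ and $w_1=1$. Then $w_i\in K$, and we put $x_i=\sigma(w_i)/w_i$.

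\begin{corollary}\label{CuspCor}
If $k\epsilon_\sigma<2$, then $(\sum_iA_ix_i^k)^2/(\sum_iA_ix_i^2)^k$ is the same in all periodic directions. It is zero if $k$ is odd and $h_\sigma$ has a zero of odd order.
\end{corollary}

\begin{proof}
Make the direction horizontal and let $\tau=iy$ with $y\to\infty$. Scale $\omega_\sigma$ to have periods $\sigma(w_i)$ on the core curves. It then converges to a stable form. On the $i$-th cylinder, $\phi_\sigma-x_i$ decays exponentially with the distance to the boundary. Since $d\xi\wedge d\eta$ is $1/y$ times the area form of $\omega_\tau$, it follows that $\ell(\phi_\sigma^k)\to\sum A_ix_i^k$, and likewise for the second moment. Now apply Theorem~\ref{Conservation} in the form proved above.

For the last claim, return to the scaling \eqref{Periods}. Then $\ell(\phi_\sigma^k)$ is holomorphic on $\bH$, and its square is a constant multiple of $h_\sigma^k$. If $h_\sigma^k$ has a zero of odd order, the constant is zero.
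\end{proof}

We may take $k=3$ whenever $\lambda_\sigma>1/3$. We may also take $k=3$ for every Veech surface in the principal stratum, where $\epsilon_\sigma\le1/2$.

\section{Asymptotics of Periods at a Critical Point}\label{AsympSect}

Throughout this section, $(X,\omega)$ and $\sigma$ satisfy the hypotheses of Theorem~\ref{DegreeOne}.

\subsection{The Tangent Vector}

The pole of $\phi_\sigma$ on the sphere is one of the zeros of $q$. Since $\phi_\sigma$ is never constant, it has degree one for every $\tau$. We use $x=\phi_\sigma$ as the coordinate on the sphere and write
\[
\omega_\tau=G\,dx,\qquad G=\beta(\tau)\prod_{i=1}^n\big(x-a_i(\tau)\big)^{\mu_i},\qquad P=\prod_{i=1}^n(x-a_i).
\]
Here the $a_i$ are the finite singularities of $q$, and $2\mu_i$ is the order of $q$ at $a_i$. Thus $\mu_i=-1/2$ or $\mu_i>0$. At infinity, $G$ has order $x^{-N-1}$, where $N>1$ is the number $N_i$ attached to this zero. We have
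\[
n\ge7 .
\]
Indeed, if $\infty$ is the only zero of $q$, then it has order at least three because $g\ge3$, and there are at least seven poles. Otherwise there are at least six poles and one finite zero.

By Lemma~\ref{Divisors}, there is a point $\tau_0$ with $h_\sigma(\tau_0)=0$. From now on $(X,\omega)$ denotes the surface at $\tau_0$. After rescaling $\omega$, we have near $x=0$
\[
G=x^{\mu}\,\cG,\qquad \cG=1+O(x).
\]
There are three cases, according to the nature of the point $x=0$. They are listed in Table~\ref{Cases}, together with a function $\psi$ on the sphere.

\begin{table}[ht]
\[
\begin{array}{c|c|c|c}
\text{Case}&\text{The point }x=0&\mu&\psi\\ \hline
1&\text{a zero of }q&>0&1/x\\
2&\text{a regular point}&0&-1/x^2+\cG'(0)/x\\
3&\text{a pole of }q&-1/2&-1/x
\end{array}
\]
\caption{The three possibilities at a critical point of $\varphi_\sigma$.}\label{Cases}
\end{table}

In each case $\psi\omega$ has no residues and is regular on $Z$. It therefore defines a class in $H^1(X,Z;\bC)$.

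\begin{lemma}\label{Tangent}
The classes $[\omega]$ and $[\psi\omega]$ span the plane $\bC\,d\xi+\bC\,d\eta\subset H^1(X,Z;\bC)$.
\end{lemma}

\begin{proof}
Here a dot denotes the derivative at $\tau_0$ with $x$ held fixed. The relative periods of $\dot G\,dx$ and $x\dot G\,dx$ are the derivatives of those of $\omega_\tau$ and $\omega_\sigma$. There are no boundary terms, because the forms vanish at the endpoints of the paths. Thus $[\dot G\,dx]=[d\eta]$.

Since $h_\sigma(\tau_0)=0$, equation \eqref{Periods} gives $x\dot G\,dx=dF$, where $F$ is meromorphic, odd under the hyperelliptic involution, and zero on $Z$. Write $F=AG$ with $A$ rational in $x$. Near $a_i$ we have $F=O((x-a_i)^{\mu_i})$, and at infinity $F=O(x^{1-N})$. So $A=A_0+A_1x+A_2x^2$ is a polynomial. Comparing the coefficients of $(x-a_i)^{\mu_i-1}$ gives
\[
a_i\dot a_i=-A(a_i)\qquad\text{for all }i.
\]
Put $b=A_1+A_2x$. The function $bG$ vanishes on $Z$, and
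\[
\dot G-(bG)'=\Big(\text{const}-\sum_i\mu_i\frac{\dot a_i+b(a_i)}{x-a_i}\Big)G .
\]

In Cases 1 and 3, some $a_i$ equals zero, so $A_0=0$. Only the term with $a_i=0$ remains in the sum, and it is a multiple of $\psi$.

In Case 2 we have $\dot a_i+b(a_i)=-A_0/a_i$, and
\[
\sum_i\frac{\mu_i}{a_i(x-a_i)}\,G=\frac{G'-\cG'(0)\,G}{x}=\Big(\frac Gx\Big)'-\psi G .
\]
The function $G/x$ also vanishes on $Z$.

In all cases, $[d\eta]$ is therefore a combination of $[\omega]$ and $[\psi\omega]$. It is not a multiple of $[\omega]$, and the lemma follows.
\end{proof}

\subsection{Regluing a Disc}

Fix a small circle $|x|=\delta$ whose closed disc contains no singularity other than possibly $0$. For small $t$, the form $(1+t\psi)\omega$ has the same zeros as $\omega$ outside this disc. Near the circle it has a primitive
\[
w_t=\int(1+t\psi)\,x^\mu\cG\,dx,
\]
obtained by integrating term by term. The function $\zeta_t=((\mu+1)w_t)^{1/(\mu+1)}$ is a coordinate near the circle.

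Remove the disc $|x|<\delta$, and glue in the region of the $\zeta_t$-plane bounded by the image of the circle, equipped with the form $dw_t=\zeta_t^\mu\,d\zeta_t$. Passing to the double cover gives a holomorphic family $(X^t,\omega^t)$ in the stratum of $(X,\omega)$, with period coordinates $[\omega]+t[\psi\omega]$. By Lemma~\ref{Tangent}, this family lies in the $\GL$-orbit of $(X,\omega)$.

Let $x_t$ be the degree one function on the new sphere that equals $x+O(1/x)$ at infinity. Up to a scalar, the eigenform on $X^t$ is $(x_t-a(t))\,\omega^t$ for some number $a(t)$. Let $f_t$ be a primitive of $x_t\omega^t$ on the inserted disc, chosen as $\zeta_t^{\mu+1}$ times a power series in $\zeta_t$. Near the circle we regard $x_t$ and $f_t$ as functions of the old coordinate $x$. Define
\[
\chi_l=\frac{x^l\,dx}{GP},\qquad M_l(t)=\frac1{2\pi i}\oint_{|x|=\delta}f_t\,\chi_l ,
\]
where $G$ and $P$ are taken at $\tau_0$. For $l\ge1$, the form $w_t\chi_l$ is holomorphic at $x=0$. So $M_l$ does not change if we add a multiple of $w_t$ to $f_t$.

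\begin{proposition}\label{Proportional}
The functions $M_1,\dots,M_{n-4}$ are constant multiples of a single function of $t$.
\end{proposition}

\begin{proof}
The form $\chi_l$ is meromorphic on $X$ with poles only on $Z$. It thus defines a fixed class in $H^1(X\setminus Z)$, which is dual to $H^1(X,Z)$. We compute its pairing with the eigenform $\alpha_t=(x_t-a(t))\omega^t$.

Represent $[\alpha_t]$ by a smooth closed form on $X$ as follows. It equals $\alpha_t$ outside the preimage of $|x|<\delta$ and outside small discs around the other zeros. Inside each of these discs, it is the differential of a cut-off of the primitive of $\alpha_t$. When the disc contains a zero, the primitive is normalized to vanish at the corresponding zero of $\omega^t$. By Stokes' theorem, the pairing is the sum of the integrals of (primitive)$\,\cdot\,\chi_l$ over the boundaries of the discs.

At a finite zero $a_i\ne0$, the primitive is $O((x-a_i)^{\mu_i+1})$ and $\chi_l=O((x-a_i)^{-\mu_i-1})\,dx$. At infinity their product is $O(x^{l+2-n})\,dx$. Hence these discs contribute nothing if $l\le n-4$. For $1\le l\le n-4$, the pairing is therefore $4\pi i\,M_l(t)$.

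By \eqref{Periods}, the classes $[\alpha_t]$ lie in a fixed plane. Write $[\alpha_t]=A(t)[\alpha_0]+B(t)\,c$ with $c$ fixed. We have $M_l(0)=0$, because $f_0\chi_l$ is holomorphic at $x=0$. Hence each $M_l$ is a constant multiple of $B$.
\end{proof}

\subsection{Homogeneity}\label{HomSect}

The functions $M_l$ can be computed locally. The function $x_t$ has two properties: $x_t-x$ contains only negative powers of $x$, and $x_t=\Lambda_t(\zeta_t)$ for a function $\Lambda_t$ that is holomorphic on the inserted disc. At order $t^k$, the second property reads
\[
[t^k]\,x_t=([t^k]\Lambda_t)(\zeta_0)+\big(\text{a Laurent series in $x$ determined by lower orders}\big).
\]
The first property then determines both $[t^k]x_t$ and $[t^k]\Lambda_t$.

It follows that every coefficient of $f_t$, as a series in $t$ and $x$, is a polynomial in the Taylor coefficients of $\cG$. By uniqueness, these polynomials are homogeneous under the rescaling of $x$, $t$ and the Taylor coefficients that leaves $t\psi$ and $\cG$ invariant. Their constant terms are computed by taking $\cG=1$.

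\section{Proof of the Main Theorem}\label{MainSect}

We first produce the eigenform required in Theorem~\ref{DegreeOne}.

\begin{proposition}\label{FindCoordinate}
Under the hypotheses of Theorem~\ref{Main}, some $\phi_\sigma$ has degree one on the quotient sphere.
\end{proposition}

\begin{proof}
Let $N=\max N_i$, and let $z_1,\dots,z_\nu$ be the zeros of $q$ with $N_i=N$. By \eqref{Slopes}, the set $\Sigma$ of embeddings with $\lambda_\sigma=1-1/N$ has $\nu$ elements. By Lemma~\ref{PoleOrder}, for $\sigma\in\Sigma$ the function $\phi_\sigma$ has at most simple poles at $z_1,\dots,z_\nu$ and no other poles. If $\nu=1$, we are done. Otherwise $N>2$ by hypothesis, so Corollary~\ref{Products} applies to any two elements of $\Sigma$.

Let $\tau$ range over a small disc on which no $h_\upsilon$ vanishes. By Corollary~\ref{Products}, the functions $1$, $e_\sigma$ and $e_\sigma e_{\sigma'}$, for $\sigma,\sigma'\in\Sigma$, have constant coordinates in the basis $\{e_\upsilon\}$. Hence the space $\mathcal R$ of polynomials of degree at most two that vanish on $(e_\sigma)_{\sigma\in\Sigma}$ does not depend on $\tau$.

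Let $v_i(\tau)\in\bC^\Sigma$ be the vector of coefficients of the poles of the $e_\sigma$ at $z_i$. The functions $1$ and $e_\sigma$ are linearly independent, so $v_1,\dots,v_\nu$ is a basis. Let $y_1,\dots,y_\nu$ be the dual linear forms. As a function on the sphere, $y_i$ has a single simple pole, located at $z_i$. By partial fractions, $y_iy_j$ is a combination of $1$, $y_i$ and $y_j$ when $i\ne j$. Conversely, the quadratic part of an element of $\mathcal R$ vanishes on each $v_i$, since otherwise the element would have a double pole at $z_i$.

Thus the quadratic parts of the elements of $\mathcal R$ cut out exactly the points $[v_1],\dots,[v_\nu]$ of $\bP(\bC^\Sigma)$. These points are therefore independent of $\tau$.

Suppose that $\phi_\sigma$ and $\phi_{\sigma'}$ both have a pole at $z_i$, with coefficients $\beta_\sigma(\tau)$ and $\beta_{\sigma'}(\tau)$. Since $[v_i]$ is constant,
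\[
h_\sigma/h_{\sigma'}=\text{const}\cdot(\beta_\sigma/\beta_{\sigma'})^2
\]
on our disc, and hence on all of $\bH$. By Lemma~\ref{PoleOrder}, the right side has no zeros or poles. So $\sigma=\sigma'$ by Lemma~\ref{Divisors}. The $\nu$ functions $\phi_\sigma$ thus have disjoint non-empty sets of poles inside a set of $\nu$ points. Each of them has exactly one pole.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{DegreeOne}]
The surface at a critical point of $\varphi_\sigma$ satisfies one of the three cases in Table~\ref{Cases}. Proposition~\ref{Case1} excludes Case 1. In Cases 2 and 3, Proposition~\ref{Case23} shows that the surface is one of the two in the statement, up to scaling $x$ and $\omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
By Proposition~\ref{FindCoordinate} and Theorem~\ref{DegreeOne}, the orbit contains a double regular $s$-gon with $s\in\{2g+1,2g+2\}$, or a regular $2s$-gon with $s\in\{2g,2g+1\}$. Their trace fields are $\mathbb Q(\cos(2\pi/s))$ and $\mathbb Q(\cos(\pi/s))$, respectively \cite{Veech,Wright}. These fields have degree $g$ exactly in the cases listed.
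\end{proof}

\section{Case 1}\label{Case1Sect}

\begin{proposition}\label{Case1}
The point $x=0$ is not a zero of $q$.
\end{proposition}

\begin{proof}
Suppose that $\mu>0$ and $\psi=1/x$. First take $\cG=1$, and put $t'=t(\mu+1)/\mu$. Then
\[
\zeta_t=x\,(1+t'/x)^{1/(\mu+1)},
\]
and $x_t$ differs from $\zeta_t$ by a constant. Up to a multiple of $w_t$, we therefore have
\[
f_t=\frac{x^{\mu+2}}{\mu+2}\,(1+t'/x)^{p},\qquad p=\frac{\mu+2}{\mu+1}\in(1,2).
\]

For general $\cG$, Section~\ref{HomSect} shows that the additional terms of $f_t$ are multiples of $t^kx^{\mu+2-k+j}$ with $j\ge1$. Also $\chi_l=\gamma\,x^{l-1-\mu}(1+O(x))\,dx$ with $\gamma\ne0$. Hence
\[
M_l(t)=\frac{\gamma}{\mu+2}\binom{p}{l+2}(t')^{l+2}+O(t^{l+3})\qquad(l\ge1).
\]
The binomial coefficients are non-zero because $p$ is not an integer. So $M_1$ vanishes to order exactly three and $M_2$ to order exactly four. Since $n\ge7$, this contradicts Proposition~\ref{Proportional}.
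\end{proof}

\section{Cases 2 and 3}\label{Case23Sect}

We treat these cases together. Put $\kappa=1$ in Case 2 and $\kappa=2$ in Case 3, and write $x=v^\kappa$. Let $s=n+1-\kappa$ be the number of non-zero $a_i$, and let
\[
\Pi=\prod_{a_i\ne0}(1-x/a_i),\qquad \cG=\prod_{a_i\ne0}(1-x/a_i)^{\mu_i}=1+\sum_{j\ge1}c_jv^j .
\]
If $\kappa=2$, only even $j$ occur. After rescaling $\omega$, and ignoring a non-zero constant factor in $\chi_l$, we have
\[
\omega=\cG\,dv,\qquad \psi=-\frac1{v^2}+\frac{c_1}{v},\qquad \chi_l=\frac{v^{\kappa l}\,dv}{\cG\,\Pi}.
\]

We can write $x_t=v_t^\kappa+\text{const}$, where $v_t=v+O(1/v)$ at infinity and $v_t$ is a holomorphic function of $w_t$ on the inserted disc. In Case 3, the constant is the value of $x_t$ at $w_t=0$. Changing $f_t$ by a multiple of $w_t$, we may assume that
\[
f_t=\int v_t^\kappa\,dw_t=\sum_{k\ge0}t^kf_{[k]}(v).
\]

The recursion of Section~\ref{HomSect} applies to $v_t$. It shows that the coefficient of $v^{-j}$ in $f_{[k]}$ is a polynomial in $c_1,c_2,\dots$ that is homogeneous of degree
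\begin{equation}\label{Degree}
2k-j-\kappa-1,\qquad\text{where }\deg c_i=i .
\end{equation}
For $\cG=1$ we have $v_t=w_t=W:=v+t/v$ and $f_t=W^{\kappa+1}/(\kappa+1)$. In particular, the terms of degree zero have pole order at most $\kappa+1$.

\subsection{Forbidden Terms}

\begin{lemma}\label{Forbidden}
For every $k$ and every $l$ with $2\le l\le n-4$, the coefficient of $v^{-\kappa l-1}$ in $f_{[k]}/(\cG\Pi)$ is zero. In particular, the pole order of $f_{[k]}$ is not $\kappa l+1$.
\end{lemma}

\begin{proof}
Up to a constant factor, this coefficient is $[t^k]M_l$. The function $f_t$ is holomorphic in $t$ and $w_t$, and $w_t-w_0$ is $t$ times a series with a simple pole. So $f_{[k]}$ has pole order at most $k$, and $M_l=O(t^{\kappa l+1})$.

By \eqref{Degree}, the coefficient of $v^{-\kappa-1}$ in $f_{[\kappa+1]}$ is $1/(\kappa+1)$. Thus $M_1$ vanishes to order exactly $\kappa+1$, while $M_l$ vanishes to higher order for $l\ge2$. Proposition~\ref{Proportional} now gives $M_l=0$ for $2\le l\le n-4$.
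\end{proof}

\begin{lemma}\label{Linear}
Consider the terms of $f_t$ that are linear in a single coefficient $c_d$ and have pole order at least $\kappa+2$. They are non-zero multiples of
\[
c_d\;t^{\,d+\kappa+1-i}\;v^{-(d+\kappa+1-2i)},
\]
one for each $i\in\{0,\dots,\kappa+1\}$ such that $d+\kappa+1-2i\ge\kappa+2$.
\end{lemma}

\begin{proof}
Take $\cG=1+cv^d$ and work modulo $c^2$. Put $\tilde v=t/v$, so that $W=v+\tilde v$. Then $w_t=W+c\,w^{(1)}$ and $v_t=W+c\,v^{(1)}$, where
\[
w^{(1)}=\frac{v^{d+1}}{d+1}-t\,\frac{v^{d-1}}{d-1},\qquad
v^{(1)}=-\frac{\tilde v^{d+1}}{d+1}+t\,\frac{\tilde v^{d-1}}{d-1}.
\]
The second terms are omitted when $d=1$. To verify the formula for $v^{(1)}$, note that it contains only negative powers of $v$. Moreover $v^{(1)}-w^{(1)}$ is symmetric in $v$ and $\tilde v$, and so it is a polynomial in $W$ and $t$.

The coefficient of $c$ in $df_t$ is $v^{(1)}\,d(W^\kappa)+W^\kappa\,dw^{(1)}$. The second summand contributes poles of order at most $\kappa$ to $f_t$. The first summand equals
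\[
\kappa\Big(-\frac{\tilde v^{d+1}}{d+1}+t\,\frac{\tilde v^{d-1}}{d-1}\Big)\big(\tilde v^{\kappa-1}-t^\kappa\tilde v^{-\kappa-1}\big)\,d\tilde v .
\]
Integrating gives multiples of $t^i\tilde v^{\,d+\kappa+1-2i}$ for $0\le i\le\kappa+1$. If $\kappa=2$, the four products are distinct monomials. If $\kappa=1$, the two middle products are the same monomial and have the same sign. If $d=1$, only $i=0$ lies in the stated range. So no cancellation occurs.
\end{proof}

\subsection{Reduction to the Regular Polygons}

\begin{proposition}\label{Case23}
In Cases 2 and 3, the only zero of $q$ is at infinity, and $\cG^{-2}=1-cx^s$ for some $c\ne0$.
\end{proposition}

\begin{proof}
Let $d$ be the smallest index with $c_d\neq0$. The logarithmic derivative of $\cG$ with respect to $x$ is $\sum_{a_i\ne0}\mu_i/(x-a_i)$. This function is non-zero, and its numerator has degree at most $s-1$. Hence $d\le\kappa s$.

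We claim that $d=\kappa s$. A homogeneous polynomial of positive degree less than $d$ vanishes at our values of the $c_j$. A homogeneous polynomial of degree $d$ reduces to its term linear in $c_d$. By \eqref{Degree} and Lemma~\ref{Linear}, each of the numbers
\[
d+\kappa+1-2i,\qquad 0\le i\le\kappa+1,
\]
that is at least $\kappa+2$ is therefore the exact pole order of some $f_{[k]}$. We compare these numbers with Lemma~\ref{Forbidden}, using $n\ge7$.
\begin{itemize}
\item If $\kappa=1$, the orders $3,4,\dots,n-3$ are forbidden. For $d=1,2$ the order $d+2$ is among them. For $d=3,4$ the order $d$ is, and for $5\le d\le n-1$ the order $d-2$ is. So $d\ge n=s$.
\item If $\kappa=2$, the orders $5,7,\dots,2n-7$ are forbidden, and $d$ is even. For $d=2,4,6$ the order $5$ occurs. For $8\le d\le2n-4$ the order $d-3$ is forbidden. So $d\ge2n-2=2s$.
\end{itemize}
This proves the claim. It says that $\cG=1+O(x^s)$, or equivalently that
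\begin{equation}\label{Sums1}
\sum_{a_i\ne0}\mu_i\,a_i^{-k}=0\qquad(1\le k\le s-1).
\end{equation}

Next consider $f_{[d]}$. By \eqref{Degree}, the coefficients of its polar part have degree less than $2d$, so only linear terms contribute to the poles of order at least $\kappa+2$. By Lemma~\ref{Linear}, a coefficient $c_{d'}$ with $d'>d$ contributes to such poles only from order $t^{d'}$ on. Hence
\[
f_{[d]}=\gamma\,v^{-(d-\kappa-1)}+O(v^{-\kappa-1}),\qquad\gamma\ne0 .
\]
Apply Lemma~\ref{Forbidden} to this function. For both values of $\kappa$, it says that the coefficients of $x,x^2,\dots,x^{n-5}$ in $1/(\cG\Pi)$ vanish. Since $\cG=1+O(x^s)$, we get $\Pi=1+O(x^{n-4})$, that is,
\begin{equation}\label{Sums2}
\sum_{a_i\ne0}a_i^{-k}=0\qquad(1\le k\le n-5).
\end{equation}

Add half of \eqref{Sums2} to \eqref{Sums1}. The poles of $q$ drop out, and we obtain
\[
\sum_{\mu_i>0}\big(\mu_i+\tfrac12\big)\,a_i^{-k}=0\qquad(1\le k\le n-5).
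\]
Since $q$ has at least five poles, this sum has at most $n-5$ terms. The $a_i$ in it are distinct and non-zero, so the sum must be empty by the Vandermonde determinant. Thus every $\mu_i$ equals $-1/2$, and $\cG^{-2}=\Pi$. This polynomial has degree $s$ and equals $1+O(x^s)$, which proves the proposition.
\end{proof}

\begin{remark}
The assumption $g\ge3$ enters only through the inequality $n\ge7$. In $\mathcal H(2)$ we have $n=5$ and Proposition~\ref{Proportional} is vacuous, in agreement with the existence of infinitely many algebraically primitive Teichm\"uller curves in that stratum.
\end{remark}

\end{document}
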